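\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbf F}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sing}{Sing}

\title[Discrete maximal operators in arbitrary codimension]{The critical exponent of discrete maximal operators in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

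\begin{abstract}
We find the exact range of $\ell^p$-boundedness for the discrete maximal operator formed from all level sets of a system of integral forms in many variables. The codimension and the degrees are arbitrary. For a nonsingular system of total degree $D$ in $n\ge n_0(D)$ variables, the range is $p>n/(n-D)$. For a wide class of singular systems, including every quadratic system of large rank, it is determined by the densest subsystem. In both cases we prove a weak-type inequality and a pointwise ergodic theorem at the critical exponent.
\end{abstract}

\maketitle

\section{Introduction}

Magyar, Stein and Wainger \cite{MSW} proved that the maximal average over lattice spheres in $\Z^n$, $n\ge5$, is bounded on $\ell^p$ exactly when $p>n/(n-2)$. At the endpoint, Ionescu \cite{Io} obtained a restricted weak-type bound, and Lai and Liu \cite{LL} recently obtained the weak-type bound. Magyar \cite{Ma} proved an $\ell^2$ maximal theorem and a pointwise ergodic theorem for nonsingular hypersurfaces in many variables. For a form of degree $k$ the expected exponent is $n/(n-k)$; see \cite{Hu,ACHK,CH} for work in this direction.

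The study of higher codimension was begun by Anderson, Kumchev and Palsson \cite{AKP} and by Cook, Lyall and Magyar \cite{CLM}. The former showed that the bilinear maximal average over equilateral triangles in $\Z^d$ maps $\ell^p\times\ell^\infty$ to $\ell^p$ when $d\ge9$ and $p>\max\big(\frac{32}{d+8},\frac{d+4}{d-2}\big)$. They conjectured the range $d\ge7$, $p>d/(d-3)$. Lyall, Magyar, Newman and Woolfitt \cite{LMNW} proved an $\ell^2(\Z^{ds})$ bound for linear averages over the dilates of an $s$-simplex when $d\ge2s+3$. Each of these results concerns the dilates of one particular intersection of quadrics.

In this paper we treat general systems, and we take the supremum over all their level sets. Let $\F=(F_1,\dots,F_R)$ be linearly independent integral forms in $n$ variables, of degrees $k_1,\dots,k_R\ge2$. Put $D=k_1+\dots+k_R$ and
\[
\M f(x)=\sup_{N\ge1}\ \sup_{\lambda\in\Z^R}\ N^{D-n}\sum_{\substack{y\in\Z^n\cap[-N,N]^n\\ \F(y)=\lambda}}|f(x-y)|.
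\]
The normalization reflects the number of solutions predicted by the circle method \cite{Bi,BHB}. We call $\F$ \emph{nonsingular} if its Jacobian has rank $R$ at every nonzero complex solution of $\F=0$.

\begin{theorem}\label{thm1}
Let $\F$ be nonsingular and $n\ge n_0(D)$. Then $\M$ is bounded on $\ell^p(\Z^n)$ if and only if $p>p_0=n/(n-D)$, and $\M$ is of weak type $(p_0,p_0)$.
\end{theorem}

The systems that describe point configurations are singular, and for them $n/(n-D)$ need not be the right exponent. To state the answer we need some notation. Let $W_k$ be the complex span of the $F_j$ of degree $k$, and let $W=\bigoplus W_k$. A \emph{subsystem} is a subspace $X=\bigoplus X_k$ with $X_k\subseteq W_k$. Put
\[
D(X)=\sum_kk\dim X_k,\quad V(X)=\{h\in\C^n:\partial_hF=0\text{ for all }F\in X\},\quad n(X)=n-\dim V(X).
\]
Thus $n(X)$ is the number of variables on which $X$ really depends. Define
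\begin{equation}\label{mu}
\mu=\mu(\F)=\min_{X\ne0}\frac{n(X)}{D(X)}.
\end{equation}
The \emph{rank} $\rk G$ of a form $G$ is the codimension of $\Sing G=\{\nabla G=0\}$. For a space $J$ of forms, set
\[
\Delta(J)=\min_{r\in\mathbb N}\Big(\frac{\dim J}r+\dim\{G\in J:\rk G\le r\}\Big).
\]
Let $J_k$ be the span of the first partial derivatives of the forms in $W_k$, and put $\Delta=1+\sum_{k\ge3}\Delta(J_k)$. For a quadratic system $\Delta=1$.

\begin{theorem}\label{thm2}
Suppose that $\mu\ge C_0(D)\Delta$. Then $\M$ is bounded on $\ell^p(\Z^n)$ if and only if
\[
p>p_0=\frac{\mu}{\mu-1}=\max_{X\ne0}\frac{n(X)}{n(X)-D(X)},
\]
and $\M$ is of weak type $(p_0,p_0)$.
\end{theorem}

\begin{cor}
The conclusion of Theorem \ref{thm2} holds in each of the following cases.
\begin{enumerate}[\rm(i)]
\item $\F$ is any quadratic system whose nonzero rational combinations all have rank at least $r(R)$.
\item $\F=\phi(x_1)+\dots+\phi(x_d)$, where $\phi$ is any linearly independent system of integral forms of degrees at least $2$, and $d\ge d_0(\phi)$. Here $\mu(\F)=d\mu(\phi)$.
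\item $\F=(u_i\cdot u_j)_{1\le i\le j\le s}$ with $u_i\in\Z^d$ and $d\ge d_0(s)$. Here $p_0=d/(d-s-1)$.
\end{enumerate}
\end{cor}

In (iii) the supremum runs over $s$-simplices of all shapes. For $s=2$ it identifies $d/(d-3)$ as the exact threshold for triangles of all shapes. Applied to the tensor product of $f$ with the indicator of a large cube, it also gives the bound conjectured in \cite{AKP} when $d$ is large. Our thresholds for the number of variables are far from optimal, and we do not reach $d=7$.

The maximal inequalities lead to a pointwise ergodic theorem that includes the endpoint.

\begin{theorem}\label{thm3}
Let $\F$ and $p_0$ be as in Theorem \ref{thm1} or \ref{thm2}. Let $\mathcal V_i=\{y\in\Z^n:\F(y)=\lambda_i\}$ satisfy $\mathcal V_i\subseteq[-N_i,N_i]^n$ and $|\mathcal V_i|\gtrsim N_i^{n-D}$, where $N_i\to\infty$. Let $T$ be a measure-preserving action of $\Z^n$ on a probability space, with every subgroup of finite index acting ergodically. Then, for every $f\in L^{p_0}$,
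\[
\frac1{|\mathcal V_i|}\sum_{y\in\mathcal V_i}f\circ T^y\longrightarrow\int f\qquad\text{almost everywhere.}
\]
\end{theorem}

The circle method writes each average as an integral of oscillatory operators $K_\alpha$. It is customary to bound each $K_\alpha$ by interpolating between $\ell^1$ and $\ell^2$, which ties the range of $p$ to the strength of Weyl's inequality. We show instead that the large values of $K_\alpha g$ lie on a few translates of a Bohr set attached to $\alpha$. We then prove a sharp estimate of Kakeya type for the overlap of these translates as $\alpha$ varies (Proposition \ref{p4}). In that estimate the gains have exponents proportional to $\mu$, while the losses have exponents that depend only on $D$. Weyl's inequality therefore affects only the number of variables.

Several ingredients have familiar sources. Lemma \ref{large} uses the Hal\'asz--Montgomery method. The selection of independent rows in Lemma \ref{entropy} follows \cite{Bi,Di,Sc}. The sampling in Section \ref{s4} is a form of dependent random choice \cite{FS}, and was suggested in part by list decoding \cite{GGR}. The bootstrap in Lemma \ref{real} is that of Nagel, Stein and Wainger \cite{NSW}. Formula \eqref{mu} resembles the finiteness criterion for Brascamp--Lieb inequalities \cite{BCCT}.

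Section \ref{s2} collects the algebraic facts and exponential sum estimates that we need. Section \ref{s3} reduces the theorems to three propositions. We prove the overlap estimate in Section \ref{s4}, and the three propositions in Sections \ref{s5} and \ref{s6}. Section \ref{s7} contains the proof of the corollary. In Section \ref{s8} we show that large rank alone does not suffice in Theorem \ref{thm2}.

\subsection*{Notation}
The letters $C,c$ denote positive constants that depend \emph{only on $D$} and may change from line to line. Constants implied by $\lesssim$ and $O(\cdot)$ may depend on $n$, $\F$ and other fixed data. The parameter $N$ is a power of two, large in terms of these data. We write $|\cdot|$ for the maximum norm, for cardinality and for Haar measure, and $\|\cdot\|$ for the distance to the nearest integer point. Also $e(t)=e^{2\pi it}$, $\br t=\max(t,1/t)$ and $R_k=\dim W_k$. The coordinates of $\alpha\in\T^R$ with $k_j=k$ form the block $\alpha^{(k)}$, and $F_{\alpha,k}=\sum_{k_j=k}\alpha_jF_j$. For $S\subseteq\T^R$ we put $\vol S=N^D|S|$.

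\section{Background material}\label{s2}

\begin{lemma}\label{alg}
The minimum in \eqref{mu} is attained at a rational subsystem. If $\F$ is nonsingular, then $\dim\Sing F<R$ for every nonzero $F\in W_k$; moreover $n(X)>n-R$ for all $X\ne0$, and $n(W)=n$. In that case $\mu=n/D$ once $n\ge RD$.
\end{lemma}

\begin{proof}
We have $V(X+X')=V(X)\cap V(X')$ and $V(X\cap X')\supseteq V(X)+V(X')$. Hence the nonnegative function $n(X)-\mu D(X)$ is submodular, and its zeros are closed under sums. The largest zero is fixed by all automorphisms of $\C$, so it is rational.

Let $\F$ be nonsingular, and complete $F$ to a homogeneous basis of $W$. The other $R-1$ basis forms have no nonzero common zero on $\Sing F$, so $\dim\Sing F<R$. If $\partial_hF=0$, then $F(h)=0$ and $\nabla F(h)=0$. This gives the remaining claims.
\end{proof}

We use the following \emph{box principle}. Let $\Gamma$ be a fixed subgroup of $\Z^n$. Suppose that a homomorphism $\psi:\Z^n\to\T^m$ maps a proportion $t$ of a lattice cube of side $\asymp P$ into a cube of side $O(\delta)$. Then $\|\psi(u)\|<\delta$ for a proportion $\gtrsim t$ of the $u\in\Gamma$ with $|u|\le P$. To see this, subdivide both cubes, sort the points by their coset of $\Gamma$, and take differences in the largest class.

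For a form $G$ of degree $k-1\ge2$ and $\mathbf u=(u_1,\dots,u_{k-2})$, write $G[\mathbf u]=\partial_{u_1}\cdots\partial_{u_{k-2}}\nabla G$. Let $0<t\le1$. A real form $G$ is \emph{$t$-biased} if $\|G[\mathbf u]\|<1/N$ for a proportion at least $t$ of the integer tuples with $|\mathbf u|\le N$. A linear form is $t$-biased if its coefficients lie within $t^{-1/n}/N$ of integers.

\begin{lemma}\label{weyl}
Let $G$ be a real form of degree $k-1$, where $2\le k\le D$.
\begin{enumerate}[\rm(i)]
\item Let $\deg G_0<k-1$, let $\omega$ lie in a bounded subset of $C_c^\infty(\R^n)$, and let $0<\tau\le1$. If $|\sum_x\omega(x/N)e(G(x)+G_0(x))|\ge\tau N^n$, then $G$ is $t$-biased with $t\gtrsim\tau^C$.
\end{enumerate}
Now let $k\ge3$ and let $G$ be $t$-biased.
\begin{enumerate}[\rm(i)]\setcounter{enumi}{1}
\item If $1\le P\le N$, then $\|G[\mathbf u]\|<P^{k-2}N^{1-k}$ for a proportion $\gtrsim t$ of the tuples with $|\mathbf u|\le P$.
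\item For a fixed injective linear map $\Lambda:\Z^v\to\Z^n$, the form $G\circ\Lambda$ is $t'$-biased with $t'\gtrsim t$.
\item Modulo $1$, each partial derivative of $G$ of order $k-1$ lies in a union of $O(t^{-C})$ intervals of length $N^{1-k}$, which does not depend on $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=2$, part (i) is Poisson summation. For $k\ge3$, difference $k-2$ times. The inner sum is then $O(N^n(1+N\|G[\mathbf u]\|)^{-n-1})$, and the box principle gives (i). Part (ii) is the usual iteration of Davenport's shrinking lemma; see \cite[Lemmas 2.3 and 2.4]{Bi}. For (iii), apply the box principle to each $u_i$ in turn.

For (iv), take $P=A/t$ with $A$ a large constant. The claim is trivial if $P>N$. Otherwise use (ii), and restrict each $u_i$ to a chosen coordinate axis by the box principle. Some surviving tuple has all $u_i\ne0$. Hence the derivative $\theta$ in question satisfies $\|q\theta\|<P^{k-2}N^{1-k}$ for some $1\le q\le P^{k-2}$.
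\end{proof}

Applied to each coefficient, part (iv) covers the biased forms in a space $J$ by $O(t^{-C\dim J})$ cubes. We need a much smaller exponent.

\begin{lemma}\label{entropy}
Let $3\le k\le D$, and let $J$ have a basis $G_1,\dots,G_m$ of integral forms of degree $k-1$. The set of $\theta\in\T^m$ for which $G_\theta=\sum\theta_iG_i$ is $t$-biased can be covered by $O(t^{-C(1+\Delta(J))})$ cubes of side $N^{1-k}$.
\end{lemma}

\begin{proof}
Let $r$ attain the minimum defining $\Delta(J)$, and let $\delta=\dim\{G\in J:\rk G\le r\}$. Put $P=(A/t)^{2/r}$ with $A$ a large constant. If $P>N$, the trivial bound $N^{(k-1)m}$ suffices. So assume $P\le N$.

The cone $\{\mathbf u:G[\mathbf u]=0\}$ meets the diagonal in $\Sing G$, so its codimension is at least $\rk G$. Let $J'\subseteq J$ be a subspace with $\dim J'>\delta$. It contains a subspace $J''$ of dimension $\min(\lceil r/2\rceil,\dim J'-\delta)$ whose nonzero elements have rank greater than $r$. The map $G\mapsto G[\mathbf u]$ is then injective on $J''$, except when $\mathbf u$ lies in a variety of codimension at least $r/2$. This variety is defined by minors of bounded degree. It therefore contains a proportion $O(P^{-r/2})=O(t/A)$ of the integer tuples with $|\mathbf u|\le P$.

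Choose $s=\lceil2m/r\rceil$ such tuples independently at random. Apply the last paragraph to the successive kernels, together with Lemma \ref{weyl}(ii). For each biased $G_\theta$, with probability $\gtrsim t^s$,
\[
\|G_\theta[\mathbf u_i]\|<P^{k-2}N^{1-k}\ \ (i\le s),\qquad\dim\{G\in J:G[\mathbf u_1]=\dots=G[\mathbf u_s]=0\}\le\delta.
\]
Let $Z$ be a maximal $N^{1-k}$-separated set of biased points $\theta$. One choice of the tuples works for a subset $Z'$ with $|Z'|\gtrsim t^s|Z|$.

Select $m$ independent linear forms in $\theta$ from the coordinates of the $G_\theta[\mathbf u_i]$ and at most $\delta$ derivatives of $G_\theta$ of order $k-1$. They make up an integer matrix $\mathsf B$ with entries $O(P^{k-2})$. By Lemma \ref{weyl}(iv), the set $\mathsf BZ'$ is covered by $O(P^{(k-2)m}t^{-C\delta})$ cubes of side $N^{1-k}$. Let $\sigma_i$ be the singular values of $\mathsf B$. The preimage in $\T^m$ of one such cube is covered by
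\[
O\Big(|\det\mathsf B|\prod_i\max(1,1/\sigma_i)\Big)=O\Big(\prod_i\max(\sigma_i,1)\Big)=O(P^{(k-2)m})
\]
cubes of the same size. Hence $|Z|\lesssim t^{-s-C\delta}P^{2(k-2)m}$, as required.
\end{proof}

A \emph{test map} $\pi=(\pi_k)$ consists of integer matrices $\pi_k$ acting on the coefficient vectors of forms of degree $k-1$. We say that $\pi$ has \emph{entropy} $\kappa\ge1$ if, for all $k$, $t$ and $N$, it maps the $t$-biased real forms in $J_k$ into $O(t^{-\kappa})$ cubes of side $N^{1-k}$ modulo $1$. By Lemma \ref{entropy}, the identity has entropy $C\Delta$. Other test maps are needed only for Theorem \ref{thm1}.

A set $U\subset\Z^n$ is \emph{$\alpha$-coherent in degree $k$}, for $\pi$, if
\[
|h|\le N\quad\text{and}\quad\|\pi_k\partial_hF_{\alpha,k}\|\le N^{1-k}\qquad(h\in U-U).
\]
It is \emph{$\alpha$-coherent} if this holds for all $k$. When $\pi$ is the identity we say \emph{fully coherent}. Constant factors in these inequalities can be changed by splitting $U$ into $O(1)$ parts.

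Fix $w\in C_c^\infty((-2,2)^n)$ with $0\le w\le1$ and $w=1$ on $[-1,1]^n$. Put
\[
K_\alpha f(x)=N^{-n}\sum_yw\Big(\frac{x-y}N\Big)e(\alpha\cdot\F(x-y))f(y),\qquad\|f\|_{p,N}=\Big(N^{-n}\sum_x|f(x)|^p\Big)^{1/p},
\]
and let $K_\alpha^t$ be the transpose of $K_\alpha$. Call $g$ \emph{normalized} if it is supported in $[-4N,4N]^n$ and $\|g\|_{2,N}\le1$. Then $K_\alpha^tg$ is $O(1)$ and is supported in $I=\Z^n\cap[-6N,6N]^n$.

\begin{lemma}\label{large}
Let $\pi$ have entropy $\kappa$. Fix the blocks $\alpha^{(l)}$ with $l\ge k$, and let $\varpi$ be a probability measure, possibly a point mass, on the other blocks. Let the $g_\alpha$ be normalized and let $0<\sigma\le1$. Suppose that $|\int K_\alpha^tg_\alpha\dd\varpi|\ge\sigma$ on a set $U$ that is fully $\alpha$-coherent in all degrees $l>k$. Then $U$ splits into $O(\sigma^{-C\kappa})$ sets that are $\alpha$-coherent in degree $k$ for $\pi$.
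\end{lemma}

\begin{proof}
Work in $L^2$ of the product of $\varpi$ and $N^{-n}$ times counting measure. The vectors $v_y=w((x-y)/N)e(\alpha\cdot\F(x-y))$, $y\in U$, have norm $O(1)$. Each has inner product at least $\sigma$ in modulus with one fixed vector of norm at most $1$. If $m$ of them have pairwise inner products below $\sigma^2/2$ in modulus, then $\sigma^2m^2\le O(m)+\sigma^2m^2/2$, so $m\lesssim\sigma^{-2}$. Take a maximal such family in each residue class modulo $D!$. This splits $U$ into $O(\sigma^{-2})$ sets. Each contains a point $y_0$ such that, for all its points $y$, we have $h=y_0-y\in D!\,\Z^n$ and
\[
\Big|\sum_xw\Big(\frac{x+h}N\Big)w\Big(\frac xN\Big)e\big(\alpha\cdot(\F(x+h)-\F(x))\big)\Big|\ge\tfrac12\sigma^2N^n
\]
for some value of the lower blocks of $\alpha$.

For $l>k$ we can write $\partial_hF_{\alpha,l}=G+G'$, where $G$ is integral and $G'$ has coefficients $O(N^{1-l})$. Then
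\[
F_{\alpha,l}(x+h)-F_{\alpha,l}(x)=\sum_{i\ge1}\frac1{i!}\partial_h^{i-1}(G+G').
\]
The terms involving $G$ are integral. The others form a polynomial in $x/N$ with bounded coefficients, which we absorb into the weight. By Lemma \ref{weyl}(i), the form $\partial_hF_{\alpha,k}$ is $t$-biased with $t\gtrsim\sigma^C$. It remains to sort the points $y$ by the cube that contains $\pi_k\partial_hF_{\alpha,k}$, and by their position in $I$.
\end{proof}

\section{Proofs of Theorems \ref{thm1}--\ref{thm3}}\label{s3}

We assume the hypotheses of Theorem \ref{thm1} or Theorem \ref{thm2}. In either case $\mu$ is large in terms of $D$, and $p_0$ is the exponent conjugate to $\mu$. Write $p=p_0$.

The \emph{height} $\hgt(\alpha)$ is the least $Q\ge1$ for which there are $q\le Q$ and $a\in\Z^R$ with $\|\alpha_j-a_j/q\|\le QN^{-k_j}$ for all $j$. Let $\gamma=\gamma(D)>0$ be the small constant fixed after Lemma \ref{struct}, and let $\eta=\gamma/4$. Put
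\[
A_{N,\lambda}f(x)=N^{D-n}\sum_{\F(y)=\lambda}w(y/N)f(x-y)=N^D\int_{\T^R}K_\alpha f(x)e(-\alpha\cdot\lambda)\dd\alpha.
\]
Bounded scales are controlled by the Hardy--Littlewood maximal operator $M_{HL}$, so
\[
\M f\lesssim M_{HL}f+\sup_{N,\lambda}A_{N,\lambda}|f|.
\]

Fix $\chi\in C_c^\infty((-2,2)^R)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]^R$. To each reduced fraction $a/q\in\T^R$ with $q\le N^\eta$ we attach the cutoff $\chi\big((N^{k_j-\eta}(\alpha_j-a_j/q))_j\big)$. These cutoffs have disjoint supports. Inserting them in the integral gives
\[
A_{N,\lambda}=\sum_{Q=1,2,4,\dots}A^Q_{N,\lambda}+E_{N,\lambda},
\]
where $A^Q_{N,\lambda}$ collects the fractions with $Q\le q<2Q$. The remainder $E_{N,\lambda}$ involves only points of height greater than $N^\eta$. We estimate it with the weight
\[
\vartheta_N(t)=\min\Big(N^\eta,\ \min_{1\le j\le D}\br{t/N^j}\Big).
\]

\begin{prop}\label{p1}
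Given any function $\lambda:\Z^n\to\Z^R$, put $\mathcal Ef(x)=E_{N,\lambda(x)}f(x)$. Let $g$ be normalized and $\Phi=|\mathcal E^tg|$. Then
\[
N^{-n}\sum_y\Phi(y)^\mu\,\vartheta_N(\Phi(y))\lesssim1.
\]
\end{prop}

Below, $\alpha\mapsto\alpha^*$ denotes any measurable map with $\|\alpha_j^*-\alpha_j\|\le N^{-k_j}$ for all $j$.

\begin{prop}\label{p2}
Let $1\le Q\le N^\gamma$, and let $\Omega$ be a measurable set on which $Q\le\hgt\le2Q$. If $f$ is supported in $[-2N,2N]^n$, then
\[
N^D\int_\Omega\|K_{\alpha^*}f\|_{2,N}\dd\alpha\lesssim Q^{-c}\|f\|_{p,N}.
\]
\end{prop}

\begin{prop}\label{p3}
One has $\big\|\sup_{N,\lambda}|A^Q_{N,\lambda}f|\big\|_p\lesssim Q^{-c}\|f\|_p$.
\end{prop}

Propositions \ref{p1} and \ref{p2} are proved in Section \ref{s5}. Proposition \ref{p3} is deduced from Proposition \ref{p2} in Section \ref{s6}.

\subsection{Boundedness}
For $f,\Phi>0$ and $0<a\le1$ we claim that
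\begin{equation}\label{young}
af\Phi\le a^2\Phi^\mu\vartheta_N(\Phi)+f^p\vartheta_N(f^{p-1})^{-1/(2\mu)}.
\end{equation}
Write $\Phi=zf^{p-1}$. The first term on the right suffices unless $az^{\mu-1}\vartheta_N(\Phi)<1$. In that case $az\le(z\vartheta_N(\Phi))^{-1}$ if $z\ge1$, while $az\le z^{1/2}(az^{\mu-1})^{1/(2\mu)}$ if $z<1$. Either way $az\le(\br z\vartheta_N(\Phi))^{-1/(2\mu)}$. Since $\vartheta_N(f^{p-1})\le\br z\vartheta_N(\Phi)$, this proves \eqref{young}.

Let $f\ge0$ and let $A$ be a large constant. Suppose that $\sup_\lambda|E_{N,\lambda}f|>A$ at exactly $a^2N^n$ points of $[0,N)^n$, with $a>0$. Choose $\lambda(x)$ at these points, and choose $g$ of modulus $1/a$ there and zero elsewhere, so that $Aa^2\le N^{-n}\sum af\Phi$. By \eqref{young} and Proposition \ref{p1}, for $A$ large enough,
\[
a^2N^n\le\sum_{y\in I}f(y)^p\vartheta_N(f(y)^{p-1})^{-1/(2\mu)}.
\]
Sum this over a tiling by cubes of side $N$, and then over $N$. We have $\sum_N\vartheta_N(t)^{-1/(2\mu)}\lesssim1$ uniformly in $t$, so
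\[
\big|\big\{\textstyle\sup_{N,\lambda}|E_{N,\lambda}f|>A\big\}\big|\lesssim\|f\|_p^p.
\]
By homogeneity and Proposition \ref{p3}, $\M$ is of weak type $(p_0,p_0)$. Testing this on indicators of large cubes shows that the kernels defining $\M$ have bounded mass. Hence $\M$ is bounded on $\ell^\infty$, and interpolation covers all exponents above $p_0$.

\subsection{Sharpness}
Let $X$ be a rational minimizer in \eqref{mu}. After a unimodular change of variables, the forms in $X$ depend only on $x'$, where $x=(x',x'')$ and $x'\in\Z^{n(X)}$. Let $f$ be the indicator of $\{x'=0,\ |x''|\le2P\}$. Take $x$ with $|x|\le P$ and $x'\ne0$. On the points $y=(x',y'')$ with $|y''|\le|x'|$ we have $f(x-y)=1$, and $\F$ takes $O(|x'|^{D-D(X)})$ values there. Taking $\lambda$ to be the most frequent value gives
\[
\M f(x)\gtrsim|x'|^{D(X)-n(X)}=|x'|^{-n(X)/p_0}.
\]
Thus $\|\M f\|_s/\|f\|_s\to\infty$ as $P\to\infty$, for every $s\le p_0$. This proves Theorems \ref{thm1} and \ref{thm2}.

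\subsection{Pointwise convergence}
By Calder\'on's transference principle \cite{Ca}, our maximal inequalities hold for the action $T$. It is therefore enough to show that $\sup_\lambda|A_{N,\lambda}f|\to0$ almost everywhere when $f$ is bounded and has mean zero.

In Proposition \ref{p1}, separate the points with $\Phi\le N^{1/2}$ from the rest. H\"older's inequality gives $N^{-n}\sum\Phi\lesssim N^{-\eta/\mu}$. Hence $\|\sup_\lambda|E_{N,\lambda}f|\|_{L^1}\lesssim N^{-\eta/\mu}\|f\|_\infty$, which is summable in $N$.

By Proposition \ref{p3}, it remains to treat $A^Q_{N,\lambda}f$ for fixed $Q$ and for $f$ in a dense class of functions of mean zero. By the ergodicity hypothesis, such a class is spanned by the functions $g-g\circ T^h$ with $g$ bounded and $h\in(2Q)!\,\Z^n$. Formula \eqref{kernel} below shows that translation by $h$ changes the kernel of $A^Q_{N,\lambda}$ by $O_{Q,h}(N^{-1/2})$ in $\ell^1$. This proves Theorem \ref{thm3}.

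\section{The overlap estimate}\label{s4}

Fix a test map $\pi$. Define $V_\pi(X)$, $n_\pi(X)$ and $\mu_\pi$ as in the introduction, with the condition $\pi_k\partial_hF=0$, $F\in X_k$, in place of $\partial_hF=0$. In this section we omit the subscript $\pi$, coherence refers to $\pi$, and we assume only that $\mu$ is large in terms of $D$.

Call a rational subsystem $X$ \emph{nearly critical} if $n(X)\le\mu(D(X)+\frac14)$. Let $\mathcal J$ be the set of values of $D(X)$ on the nonzero nearly critical subsystems, and put
\[
\Theta_Q(M)=\min\Big(Q\br M,\ \min_{j\in\mathcal J}\br{M/N^j}\Big).
\]

\begin{prop}\label{p4}
Let $1\le Q\le N$, and let $\Omega\subseteq\T^R$ be a measurable set on which $\hgt\ge Q$. For $\alpha\in\Omega$, let $U_\alpha\subseteq I$ be a union of at most $L$ sets that are $\alpha$-coherent. Suppose that the sets $S_y=\{\alpha\in\Omega:y\in U_\alpha\}$ are measurable. Then, for all $M>0$,
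\[
|\{y:\vol S_y\ge M\}|\lesssim L^CN^nM^{-\mu}\Theta_Q(M)^{-c\mu}.
\]
\end{prop}

\subsection{Incidences in $R$ dimensions}
For $\xi\in\Z^R$, write $\xi\sim\alpha$ if $|\xi|\le N$ and $\|\xi^{(k)}\cdot\alpha^{(k)}\|\le N^{1-k}$ for every $k$. A \emph{product set} is a nonempty set $\Xi=\prod_k\Xi_k$ with $\Xi_k\subseteq\Z^{R_k}\cap[-N,N]^{R_k}$. The \emph{density} of a pair $(\Xi,S)$, where $|S|>0$, is the probability that $\xi\sim\alpha$ for uniform $\xi\in\Xi$ and $\alpha\in S$.

The basis $F_j$ identifies $W$ with $\C^R$. A rational subsystem $X$ then has an annihilator $X^\perp=\bigoplus X_k^\perp$ in $\mathbb Q^R$. Put $\rho_k=\dim X_k^\perp$ and $\rho(X)=\sum\rho_k$, so that $D(X)=\sum k(R_k-\rho_k)$.

\begin{lemma}\label{inc}
Suppose that $(\Xi,S)$ has density at least $1/T$. Then there is a rational subsystem $X$, with each $X_k^\perp$ spanned by elements of $\Xi_k$, such that:
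\begin{enumerate}[\rm(a)]
\item some $\alpha\in S$ satisfies $\xi\sim\alpha$ for $\gtrsim T^{-C}|\Xi|$ elements $\xi\in\Xi\cap X^\perp$;
\item $|\Xi|\vol S\lesssim T^CN^{D(X)+\rho(X)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\xi_0,\dots,\xi_R\in\Xi$ and $\alpha\in S$ independently. With probability at least $T^{-R-1}$, all $\xi_i\sim\alpha$. Given this event, the joint law is invariant under permuting $\xi_0^{(k)},\dots,\xi_R^{(k)}$, separately for each $k$. Among these $R+1$ vectors, a basis of their span with maximal volume omits at least one. By Cramer's rule, the omitted vectors have coordinates in $[-1,1]$ with respect to that basis. By symmetry, with conditional probability $\gtrsim1$ the vector $\xi_0^{(k)}$ can be omitted for every $k$.

Now fix $\xi_1,\dots,\xi_R$ suitably. We obtain independent vectors $\zeta_{k,i}\in\Xi_k$, $i\le\rho_k$, for which the sets
\begin{gather*}
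\Xi'=\Big\{\xi\in\Xi:\xi^{(k)}\in\sum_i[-1,1]\zeta_{k,i}\text{ for all }k\Big\},\\
S'=\{\alpha\in S:\|\zeta_{k,i}\cdot\alpha^{(k)}\|\le N^{1-k}\text{ for all }k,i\}
\end{gather*}
have the following property. The related pairs in $\Xi'\times S'$ have measure at least $\delta|\Xi||S|$, where $\delta\gtrsim T^{-R-1}$. Let $X_k^\perp$ be the span of the $\zeta_{k,i}$. Then (a) holds.

Part (b) is trivial if $N\le C/\delta$, so assume otherwise. Choose $\beta_{k,i}\in\R^{R_k}$ dual to the $\zeta_{k,i}$. Consider the translates of $S'$ by the vectors
\[
\beta=\sum_{k,i}3N^{1-k}t_{k,i}\beta_{k,i},\qquad t_{k,i}\in\Z\cap[0,c\delta N^{k-1}].
\]
Pairing with the $\zeta_{k,i}$ shows that they are disjoint. Their union $S^+$ thus has measure $\gtrsim\delta^R|S'|\prod_kN^{(k-1)\rho_k}$.

Let $K=\lceil10/\delta\rceil$. If $\xi\in\Xi'$ and $\xi\sim\alpha$, then $\|\xi\cdot(\alpha+\beta)\|\le R/N+3Rc\delta\le1/(2K)$. Hence the Fej\'er kernel $\sum_{|j|<K}(1-|j|/K)e(j\xi\cdot\alpha)$ has mean at least $4K\delta/\pi^2>2$ on $\Xi'\times S^+$. It follows that, for some $j\ne0$, the mean of $e(j\xi\cdot\alpha)$ has modulus $\gtrsim\delta$. The Cauchy--Schwarz and Bessel inequalities give $|\Xi'||S^+|\lesssim\delta^{-2}$. Since $|\Xi'||S'|\ge\delta|\Xi||S|$, this proves (b).
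\end{proof}

For a rational subsystem $X$, let $\Xi_X(\alpha_1,\dots,\alpha_s)$ be the product set of all $\xi\in X^\perp\cap\Z^R$ with $|\xi|\le N$ and $\xi\sim\alpha_i$ for each $i$. Put
\[
\nu_X(\alpha)=N^{-\rho(X)}|\Xi_X(\alpha)|\le3^R,\qquad\mathfrak M(X,H)=\{\alpha:\nu_X(\alpha)\ge1/H\}.
\]
The sets $\mathfrak M(X,H)$ serve as major arcs relative to $X$.

\begin{lemma}\label{struct}
Let $1\le H\le N^c$. Then $\vol\mathfrak M(X,H)\lesssim H^CN^{D(X)}$, and $\mathfrak M(X,H)$ is nonempty for only $O(H^C)$ subsystems $X$. Moreover, if $\hgt(\alpha)\ge Q$ with $1\le Q\le N$, then $\nu_0(\alpha)\lesssim Q^{-c}$.
\end{lemma}

\begin{proof}
Let $\rho=\rho(X)$, and let $\Xi$ be the set of all lattice points of $X^\perp$ in $[-N,N]^R$. If $\mathfrak M(X,H)$ is nonempty, then $|\Xi|\ge N^\rho/H$. If its measure is positive, apply Lemma \ref{inc} with $T=3^RH$. By (a), the resulting subspace of $X^\perp$ contains $\gtrsim H^{-C}N^\rho$ points of $\Xi$, so it equals $X^\perp$. Now (b) gives the first claim.

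For a large constant $A$, some cube of side $AH$ contains $\gtrsim A(AH)^{\rho-1}$ points of $\Xi$. These cannot lie in an affine space of dimension $\rho-1$. So $X^\perp$ is spanned by integer vectors of size $O(H)$, which gives the second claim.

Finally, suppose that $\nu_0(\alpha)\ge1/H$. Fix $j$ and put $k=k_j$. There are $\gtrsim N/H$ integers $|t|\le N$ for which $t\alpha_j$ lies in one arc of length $2N^{1-k}$. Two of them differ by some $1\le q\lesssim H$, and $\delta=\|q\alpha_j\|\le2N^{1-k}$. Along a residue class modulo $q$, the point $t\alpha_j$ moves in steps of length $\delta$ and winds $O(1)$ times around $\T$. Hence $N/(qH)\lesssim N^{1-k}/\delta$, so $\delta/q\lesssim HN^{-k}$. Thus $\hgt(\alpha)\lesssim H^R$, which implies the last claim.
\end{proof}

We now fix $\gamma\le1/(8R)$ so small that Lemma \ref{struct} applies for $H\le N^\gamma$, with both factors $H^C$ at most $N^{1/20}$.

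The next lemma returns us from $R$ dimensions to $n$. It is where the ratios in \eqref{mu} enter.

\begin{lemma}\label{count}
Let $U$ be $\alpha_i$-coherent for $1\le i\le s$, where $s\le C$, and let $X$ be a rational subsystem.
\begin{enumerate}[\rm(a)]
\item If $\Xi_0(\alpha_1,\dots,\alpha_s)\subseteq X^\perp$, then $U$ meets $O(1)$ translates of $V(X)$.
\item Let $u\in\mathbb N$ satisfy $n(X')-n(X)\ge u(D(X')-D(X))+R^2$ for all subsystems $X'\supsetneq X$. Put $\Xi=\Xi_X(\alpha_1,\dots,\alpha_s)$. If $U$ lies in a translate of $V(X)$, then, uniformly in $X$,
\[
|U|\lesssim N^{n-n(X)}\prod_k\big(N^{-\rho_k}|\Xi_k|\big)^{ku}\lesssim N^{n-n(X)}\big(N^{-\rho(X)}|\Xi|\big)^{2u}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a vector $b$, define $\ell_{k,b}(h)=(b\cdot\pi_k\partial_hF_j)_{k_j=k}$. Split $U$ into $O(1)$ parts. We may then assume that $\ell_{k,b}(h)$ lies in the $k$th factor of $\Xi_0(\alpha_1,\dots,\alpha_s)$ whenever $h\in U-U$ and $b$ is integral with $|b|\le n$. Since $h\in V(X)$ exactly when all these $\ell_{k,b}(h)$ lie in $X_k^\perp$, part (a) follows.

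For (b), take $ku$ vectors $b_{k,i}$ for each $k$, and consider the linear map
\begin{equation}\label{onto}
(\ell_{k,b_{k,i}})_{k,i}:\ V(X)\longrightarrow\bigoplus_k(X_k^\perp\otimes\C)^{ku}.
\end{equation}
If it is not onto, there are $G_{k,i}\in W_k/X_k$, not all zero, such that $\sum b_{k,i}\cdot\pi_k\partial_hG_{k,i}=0$ for all $h\in V(X)$. Let $X'$ be spanned by $X$ and the $G_{k,i}$. For given $G_{k,i}$, this imposes $n(X')-n(X)$ independent linear conditions on $(b_{k,i})$. On the other hand, the tuples $(G_{k,i})$ with prescribed dimensions $\dim X_k'$ form a variety of dimension at most $u(D(X')-D(X))+R^2/4$. So \eqref{onto} is onto for generic complex $b_{k,i}$.

Some maximal minor is therefore a nonzero polynomial in the $b_{k,i}$, of degree at most $n$. It is nonzero at some integer point with $|b_{k,i}|\le n$. For this choice, fix $y_0\in U$. The image of $U-y_0$ has at most $\prod|\Xi_k|^{ku}$ points. Each fiber lies in an affine space of dimension $m=n-n(X)-\sum ku\rho_k$, so it has at most $(2N+1)^m$ points. The second inequality holds because $k\ge2$ and $|\Xi_k|\lesssim N^{\rho_k}$.
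\end{proof}

\subsection{Sampling}
We keep the setting of Proposition \ref{p4} and make two observations. First, suppose that $\vol(S_y\cap\Omega')\ge M'$ for all $y$ in a set $Y$. Suppose also that a set $\mathcal G$ of $s$-tuples contains at least half of $(S_y\cap\Omega')^s$ for each $y\in Y$. By Fubini's theorem,
\begin{equation}\label{fubini}
|Y|\le2\Big(\frac{\vol\Omega'}{M'}\Big)^s\sup_{(\alpha_i)\in\mathcal G\cap\Omega^s}|Y\cap U_{\alpha_1}\cap\dots\cap U_{\alpha_s}|.
\end{equation}
The intersection on the right is a union of at most $L^s$ sets, each coherent with all the $\alpha_i$.

Second, suppose that certain product sets are called \emph{large}, and that supersets of large sets are large. Suppose that $(\Xi,S)$ has density less than $1/T$ for every large $\Xi\subseteq X^\perp$. Choose $\alpha_1,\dots,\alpha_s\in S$ independently and uniformly. Conditioning on one $\alpha_i$ at a time, we get
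\begin{equation}\label{shrink}
\mathbb E\big(|\Xi|\,\mathbf 1_{\Xi\text{ large}}\big)\le T^{-s}(3N)^{\rho(X)},\qquad\Xi=\Xi_X(\alpha_1,\dots,\alpha_s).
\end{equation}

\begin{lemma}\label{cosets}
Let $1\le H\le N^\gamma$ and $z\ge N^{-2/3}$. The points $y$ with $\vol(S_y\cap\mathfrak M(X,H))\ge zN^{D(X)}$ lie in $O((LH\br z)^C)$ translates of $V(X)$.
\end{lemma}

\begin{proof}
The set $\mathfrak M(X,H)$ is invariant under the subtorus of $\T^R$ defined by $X$. If $\xi\notin X^\perp$, then $\xi\sim\alpha$ on a proportion at most $2/N$ of each coset of that subtorus. By Lemma \ref{struct}, a uniform $\alpha\in S_y\cap\mathfrak M(X,H)$ therefore satisfies $\xi\sim\alpha$ with probability $O(N^{1/20-1/3})$, which is at most $N^{-1/4}$. Take $s=5R$ and sum over $\xi$. With probability at least $1/2$ we find that $\Xi_0(\alpha_1,\dots,\alpha_s)\subseteq X^\perp$. Now let $Y$ contain one of the points $y$ from each relevant translate, and apply \eqref{fubini} and Lemma \ref{count}(a).
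\end{proof}

\subsection{Proof of Proposition \ref{p4}}
The claim is trivial for $M>N^D$. It is also trivial for $M<N^{-1/2}$, where $\Theta_Q(M)\le M^{-3}$. Otherwise write $M=zN^j$ with $j\in\{0,\dots,D\}$ and $\br z\le N^{1/2}$. Since $\Theta_Q(M)\le N^{D+1}$, any set of size $O(L^CN^{n-c\mu}M^{-\mu})$ is \emph{negligible}.

Let $\mathcal X$ be the set of rational $X$ with $D(X)=j$ and $\mathfrak M(X,N^\gamma)\ne\varnothing$. Put
\[
m_X(y)=\vol(S_y\cap\mathfrak M(X,N^\gamma)),\qquad\Omega'=\Omega\setminus\bigcup_{X\in\mathcal X}\mathfrak M(X,N^\gamma).
\]
Since $|\mathcal X|\le N^{1/8}$, each $y$ with $\vol S_y\ge M$ falls under one of the following three cases.

\medskip\noindent\emph{Case 1: $\vol(S_y\cap\Omega')\ge M/2$.}
Put $\Pi(\Xi)=\prod_k(N^{-R_k}|\Xi_k|)^k$, and call $\Xi$ large if $M\Pi(\Xi)>N^{-\gamma/2}$. Suppose that $(\Xi,S_y\cap\Omega')$ has density at least $1/T$. Take $X$ and $\alpha$ from Lemma \ref{inc}, and write
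\[
x_k=N^{-\rho_k}|\Xi_k|,\qquad x=\prod_kx_k,\qquad z_X=MN^{-D(X)}.
\]
Part (a) gives $|\Xi_k\cap X_k^\perp|\gtrsim T^{-C}|\Xi_k|$, so $x_k\lesssim T^C$. It also gives $x\lesssim T^C\nu_X(\alpha)$. Part (b) gives $z_Xx\lesssim T^C$. Therefore
\[
M\Pi(\Xi)=z_X\prod_kx_k^k\lesssim T^Cz_Xx^2\lesssim T^C\min\big(\br{z_X}^{-1},\nu_X(\alpha)\big).
\]
If $D(X)\ne j$, then $\br{z_X}\ge N^{1/2}$. If $D(X)=j$, then $\nu_X(\alpha)<N^{-\gamma}$ because $\alpha\in\Omega'$. So $\Xi$ is not large, provided that $T=N^c$ with $c$ small.

By \eqref{shrink} with $X=0$, there is an $s\le C$ such that $\Xi_0(\alpha_1,\dots,\alpha_s)$ is large with probability at most $1/2$. Apply \eqref{fubini} and Lemma \ref{count}(b), with $X=0$ and $u=\lfloor\mu\rfloor-R^2$. The number of points in this case is
\[
\lesssim(LN)^CN^n(MN^{\gamma/2})^{-u}\lesssim L^CN^{n+C-\gamma\mu/2}M^{-\mu},
\]
which is negligible.

\medskip\noindent\emph{Case 2: $m_X(y),m_{X'}(y)\ge N^{j-2/3}$ for two distinct $X,X'\in\mathcal X$.}
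By Lemma \ref{cosets}, these points lie in $O((LN)^C)$ translates of $V(X)\cap V(X')=V(X+X')$. Since $n(X+X')\ge\mu(j+2)$, their number is negligible, even after summing over $X$ and $X'$.

\medskip\noindent\emph{Case 3: $m_X(y)\ge M/4$ for some $X\in\mathcal X$.}
Lemma \ref{struct} forces $z\le N^{1/8}$. If $X$ is not nearly critical, Lemma \ref{cosets} bounds the number of points by $O((LN)^CN^{n-\mu(j+1/4)})$, which is negligible. So let $X$ be nearly critical. Then $j\in\mathcal J\cup\{0\}$. For $X'\supsetneq X$ we have $D(X')\ge j+2$, and so
\[
n(X')-n(X)\ge\mu\big(D(X')-j-\tfrac14\big)\ge\tfrac78\mu(D(X')-j).
\]
Thus Lemma \ref{count}(b) applies with $u=\lceil3\mu/4\rceil$.

Split $\mathfrak M(X,N^\gamma)$ into sets $\Omega_H\subseteq\mathfrak M(X,H)$ on which $\nu_X\asymp1/H$, where $H=2^{-i}N^\gamma\ge1$. For some $H$ we have
\begin{equation}\label{level}
\vol(S_y\cap\Omega_H)\ge z'N^j,\qquad z'=czH^{-1/100}.
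\end{equation}
Put $Z=\max(H,z')$. We claim that, for some $s\le C$, at least half of the tuples in $(S_y\cap\Omega_H)^s$ satisfy
\begin{equation}\label{small}
|\Xi_X(\alpha_1,\dots,\alpha_s)|\lesssim Z^{-5/6}N^{\rho(X)}.
\end{equation}
All tuples do so if $z'\le H$ or if $z'$ is bounded. Otherwise $Z=z'$ is large and $Z\le N^{1/8}$. Call $\Xi\subseteq X^\perp$ large if $|\Xi|>Z^{-5/6}N^{\rho(X)}$, and take $T=Z^c$. Suppose that a large $\Xi$ has density at least $1/T$ with $S_y\cap\Omega_H$. By Lemma \ref{inc}(a), the resulting subspace of $X^\perp$ contains $\gtrsim N^{\rho(X)-1/8}$ points of $\Xi$, so it equals $X^\perp$. Part (b) then gives $Z^{1/6}\lesssim T^C$, which is false when $c$ is small. The claim now follows from \eqref{shrink} and Markov's inequality.

Use Lemma \ref{cosets}, and apply \eqref{fubini}, \eqref{small} and Lemma \ref{count}(b) in each translate of $V(X)$. Since $n(X)\ge\mu j$, the number of points satisfying \eqref{level} is
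\[
\lesssim(LH\br z)^CN^{n-\mu j}Z^{-5\mu/4}=(LH\br z)^CN^nM^{-\mu}(zZ^{-5/4})^\mu.
\]
We have $zZ^{-5/4}\lesssim(H\br z)^{-1/10}$. For $z\le1$ this follows from $Z\ge H$, and for $z>1$ from $Z^{5/4}\ge H^{1/8}(z')^{9/8}$. Only $O(H^C)$ subsystems occur at level $H$. Hence the total is
\[
\lesssim L^CN^nM^{-\mu}\sum_H(H\br z)^{-\mu/20}.
\]
This suffices if $j\in\mathcal J$. If $j=0$, then $X=0$ and $z=M$, and the last part of Lemma \ref{struct} shows that only $H\gtrsim Q^c$ occurs. \qed

\section{Minor arc analysis}\label{s5}

Let $(g_\alpha)$ be a measurable family of normalized functions, and put
\[
\Phi_\Omega(y)=N^D\int_\Omega|K^t_{\alpha^*}g_\alpha(y)|\dd\alpha.
\]
In the next lemma, $\Theta_Q$ refers to the identity test map.

\begin{lemma}\label{phi}
Let $\hgt\ge Q$ on $\Omega$, where $1\le Q\le N$. Suppose that, for all $\alpha\in\Omega$ and $\sigma\le1$, the set $\{|K^t_{\alpha^*}g_\alpha|\ge\sigma\}$ splits into $O(L\sigma^{-\kappa})$ fully $\alpha^*$-coherent sets, where $\kappa/\mu$ is small enough in terms of $D$. Then
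\begin{equation}\label{dist}
|\{\Phi_\Omega\ge M\}|\lesssim L^CN^nM^{-\mu}\Theta_Q(M)^{-c\mu}\qquad(M>0).
\end{equation}
If also $Q\le N^\gamma$ and $\hgt\le2Q$ on $\Omega$, then $\|\Phi_\Omega\|_{\mu,N}\lesssim L^{C/\mu}Q^{-c}$.
\end{lemma}

\begin{proof}
An $\alpha^*$-coherent set splits into $O(1)$ sets that are $\alpha$-coherent. Since $K^t_{\alpha^*}g_\alpha=O(1)$, we have
\[
\Phi_\Omega(y)\lesssim\sum_{\sigma=1,\frac12,\frac14,\dots}\sigma\vol\{\alpha\in\Omega:|K^t_{\alpha^*}g_\alpha(y)|\ge\sigma\}.
\]
If $\Phi_\Omega(y)\ge M$, one of these volumes is $\gtrsim M\sigma^{-1/2}$. Apply Proposition \ref{p4}, in which we may take $c\le1/2$, and note that $\Theta_Q(M\sigma^{-1/2})\ge\sigma^{1/2}\Theta_Q(M)$. We obtain the right side of \eqref{dist} multiplied by $\sum_\sigma\sigma^{\mu/4-C\kappa}\lesssim1$.

Under the extra hypotheses, $\vol\Omega\lesssim Q^{2R+1}$, so $\Phi_\Omega\le N^{1/2}$. For $M\le N^{1/2}$ we have $\Theta_Q(M)\ge(Q\br M)^{1/2}$. Summing \eqref{dist} over dyadic $M$ gives the last claim.
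\end{proof}

By duality, the left side in Proposition \ref{p2} is at most $\|f\|_{p,N}\|\Phi_\Omega\|_{\mu,N}$ for a suitable family $(g_\alpha)$. In Proposition \ref{p1} we take $\alpha^*=\alpha$ and $g_\alpha(x)=g(x)e(-\alpha\cdot\lambda(x))$. Then $\Phi\le\Phi_{\mathfrak m}$, where $\mathfrak m=\{\hgt>N^\eta\}$.

\subsection{Systems with $\mu\ge C_0\Delta$}
Apply Lemma \ref{large} with the identity test map, in decreasing order of the degree. This verifies the hypothesis of Lemma \ref{phi} with $L=1$ and $\kappa=C\Delta$. Proposition \ref{p2} follows at once. For Proposition \ref{p1}, take $Q=N^\eta$, so that $\vartheta_N\le\Theta_Q$. By \eqref{dist}, the sum to be estimated is $\lesssim\sum_{M\in2^\Z}\Theta_Q(M)^{1-c\mu}\lesssim1$.

\subsection{Nonsingular systems}
For a nonsingular system $\Delta$ need not be small compared with $n$, so we use a different test map. Let $\eps>0$ be small in terms of $D$ and the constants $C,c$, none of which depends on $\eps$. Let $n$ be large in terms of $D$ and $\eps$.

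\begin{lemma}\label{test}
There are an integer $r_0=r_0(D,\eps)$ and a test map $\pi$ of entropy $\eps n$ such that $n_\pi(W)=n$ and $n_\pi(X)\ge n-r_0$ for all $X\ne0$.
\end{lemma}

\begin{proof}
Let $\pi_2$ be the identity. For $k\ge3$ we take $\pi_kG=(G\circ\Lambda_1,\dots,G\circ\Lambda_s)$, with injective maps $\Lambda_i:\Z^v\to\Z^n$. Let $J$ be the space of all forms of degree $k-1$ in $v$ variables, and let $m=\dim J\asymp_Dv^{k-1}$.

A complex form of degree $k-1$ and rank at most $r$ is a sum of $O_{k,r}(1)$ reducible forms, uniformly in the number of variables; see \cite[Theorem A]{AH} or \cite{KLP}. Such forms thus fill a subset of $J$ of dimension $O_{k,r}(v^{k-2})$. Choosing first $r$ and then $v$ in terms of $D$ and $\eps$, we make $(1+\Delta(J))/m$ as small as we please. By Lemmas \ref{weyl}(iii) and \ref{entropy}, the entropy is then at most $\eps n$, provided that $sm\le2n$.

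Let $G$ have degree $k-1$ and $\rk G\ge2m$. The $m$ coefficients of $G\circ\Lambda$ are forms in $\Lambda\in\C^{n\times v}$. On the subspace $\{xb^T:x\in\C^n\}$, for a suitable $b\in\C^v$, a given nontrivial combination of them restricts to a nonzero multiple of $G(x)$. So each such combination has rank at least $2m$. The gradients of the $m$ forms are therefore independent outside a set of codimension greater than $m$. Hence $\{\Lambda:G\circ\Lambda=0\}$ has codimension at least $m$.

The pairs $(F,h)\in\mathbb PW_k\times\C^n$ form a variety of dimension less than $n+R$. It follows that $\lceil(n+R)/m\rceil$ generic integral maps $\Lambda_i$ have the property that $\pi_k\partial_hF=0$ implies $\rk\partial_hF<2m$. Let $H=\{h:\pi_k\partial_hF=0\}$, where $F\ne0$. The cone $\{(h,x):h\in H,\ \nabla\partial_hF(x)=0\}$ has dimension at least $\dim H+n-2m$, and it meets the diagonal inside $\Sing F$. By Lemma \ref{alg}, $\dim H<2m+R$.

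Let $r_0$ be the largest value of $2m+R$ over $3\le k\le D$, or $R$ if $D=2$. Appending at most $r_0$ further maps ensures that $V_\pi(W_k)=V(W_k)$. For large $n$ we still have $sm\le2n$.
\end{proof}

We may assume that $r_0\le\eps n$. Both for $\pi$ and for the identity, we then have $\mu=n/D$ and $\mathcal J=\{D\}$. By the height of a block we mean the height of the point obtained by setting the other blocks to zero.

\begin{lemma}\label{upgrade}
Let $\alpha^{(k)}$ have height at most $Q\le N^{1/3}$. A set $U$ that is $\alpha$-coherent in degree $k$ for $\pi$ splits into $O(Q^{2r_0})$ sets that are fully $\alpha$-coherent in degree $k$.
\end{lemma}

\begin{proof}
Write $\alpha^{(k)}=a/q+N^{-k}\beta$, with $a/q$ reduced and $q,|\beta|\le Q$. Let $\mathsf B_b$ be the matrix of $h\mapsto\pi_k\partial_h\sum_{k_j=k}b_jF_j$. For $h\in U-U$ we have $\|\mathsf B_ah/q\|=O(QN^{1-k})<1/q$. Hence
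\[
\mathsf B_ah\equiv0\pmod q,\qquad|\mathsf B_\beta h|\le N.
\]
The minors of $\mathsf B_b$ of order $n-r_0$ have no common complex zero $b\ne0$. By the Nullstellensatz, the greatest common divisor of $q$ and their values at $a$ is bounded. The Smith normal form then shows that $h$ lies in $O(q^{r_0})$ classes modulo $q$. By compactness, $\mathsf B_\beta$ has $n-r_0$ singular values $\gtrsim|\beta|$. So $h$ lies in $O(Q^{r_0})$ cubes of side $N/(1+|\beta|)$. Sort $U$ by these classes and cubes, and subdivide boundedly.
\end{proof}

Alternate Lemmas \ref{large} and \ref{upgrade} in decreasing order of the degree. On any set where $\hgt\le2Q$ with $Q\le N^\gamma$, this verifies the hypothesis of Lemma \ref{phi} with $L=Q^{Cr_0}$ and $\kappa=C\eps n$. Since $\mu$ is large compared with $r_0$, Proposition \ref{p2} follows.

To prove Proposition \ref{p1} we divide the values of $\Phi$ into three ranges.

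\medskip\noindent\emph{Small values.}
If $\alpha\in\mathfrak m$, some block has height greater than $N^{\eta/R}$. Let $k$ be the largest degree of such a block. By Lemmas \ref{large} and \ref{upgrade}, the set $\{|K_\alpha^tg_\alpha|\ge N^{-D-1}\}$ splits into $O(N^{C\eps n})$ sets that are coherent in degree $k$ for $\pi$. Apply Lemma \ref{count}(b), with $X=0$ and $u=\lfloor\mu\rfloor-R^2$, to the point whose only nonzero block is $\alpha^{(k)}$. By Lemma \ref{struct}, each of the sets has $O(N^{n-2c_1n})$ points, where $0<c_1=c_1(D)\le1/4$. For small $\eps$, their union has $O(N^{n-c_1n})$ points.

Integrating over $\alpha$ and using Markov's inequality, we find that $\Phi\le2/N$ outside a set of $O(N^{n+D+1-c_1n})$ points. Since $\mu\le n/2$, the points with $\Phi\le N^{c_1}$ contribute $O(1)$.

\medskip\noindent\emph{Intermediate values.}
Let $N^{c_1}\le M\le N^{D-1/4}$, so that $\Theta_1(M)\ge N^{c_1}$. Put $\mathfrak M=\{\hgt\le2N^\eta\}$ and $D_k=\sum_{k_j\le k}k_j$. Then $\Phi\le\Phi_{\mathfrak M}+\Psi_D$, where
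\[
\Psi_k(y)=N^{D_k-n}\sum_x|g(x)|\,w\Big(\frac{x-y}N\Big)\prod_{k_j\le k}\mathbf 1\{F_j(x-y)=\lambda_j(x)\}.
\]
We treat the degrees one at a time, using positivity. Clearly $\Psi_1\lesssim1$. If $R_k>0$, write
\[
\Psi_k=N^{kR_k}\int_{\T^{R_k}}\psi_\theta\dd\theta,
\]
where $\psi_\theta$ is the sum $\Psi_{k-1}$ with the factor $e\big(\sum_{k_j=k}\theta_j(F_j(x-y)-\lambda_j(x))\big)$ inserted. Then $|\psi_\theta|\le\Psi_{k-1}$.

The function $N^{-D_{k-1}}\psi_\theta$ has the form considered in Lemma \ref{large}, with $\alpha^{(k)}=\theta$, the higher blocks zero, and $\varpi$ Haar measure. So $U_\theta^{(k)}=\{|\psi_\theta|\ge1\}$ splits into $O(N^{C\eps n})$ sets that are coherent in degree $k$ for $\pi$. This remains true if we redefine $U_\theta^{(k)}=I$ when $\|\theta\|\le N^{-k}$. Put $m_k(y)=N^{kR_k}|\{\theta:y\in U^{(k)}_\theta\}|$. Then $m_k\ge1$ on $I$, and $\Psi_k\le1+m_k\Psi_{k-1}$. Therefore
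\[
\Psi_D(y)\lesssim\prod_{R_k>0}m_k(y)=\vol\Big\{\alpha:y\in\bigcap_{R_k>0}U^{(k)}_{\alpha^{(k)}}\Big\}.
\]
Apply Proposition \ref{p4}, for $\pi$, to the right side, and apply Lemma \ref{phi} to $\Phi_{\mathfrak M}$. In both we take $Q=1$ and $L=O(N^{C\eps n})$. For small $\eps$ and large $n$ we get
\[
|\{\Phi\ge M\}|\lesssim N^{n+C\eps n-cc_1\mu}M^{-\mu}\le N^{n-2}M^{-\mu}.
\]
This range therefore contributes $O(1)$.

\medskip\noindent\emph{Large values.}
Let $M=zN^D$ with $N^{-1/4}\le z\lesssim1$, and let $Y=\{\Phi\ge M\}$. Since $\Phi_{\mathfrak M}\le N$, we have $\Psi_D\ge M/2$ on $Y$. Put $Z_y=\{x:|x|\le4N,\ \F(x-y)=\lambda(x)\}$. As $V(W)=0$, the polynomial map $x\mapsto\F(x-y)-\F(x-y')$ is nonzero when $y\ne y'$. Hence $|Z_y\cap Z_{y'}|\lesssim N^{n-1}$. By the Cauchy--Schwarz inequality,
\[
z^2|Y|^2\lesssim\Big\|\sum_{y\in Y}\mathbf 1_{Z_y}\Big\|_{2,N}^2\lesssim|Y|+|Y|^2/N.
\]
So $|Y|\lesssim z^{-2}$. Since $D\mu=n$, we obtain $N^{-n}|Y|M^\mu\vartheta_N(M)\lesssim z^{\mu-3}$, which is summable over dyadic $z$. This completes the proof of Proposition \ref{p1}. \qed

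\section{The major arcs}\label{s6}

Recall that $p=p_0<2$. We first derive a Euclidean maximal theorem from Proposition \ref{p2}. For a function $u$ on $\R^n$, put
\[
\mathcal P_tu(x)=\sup_\psi\Big|\int_{\R^n}u(x-tz)w(z)\psi(\F(z))\dd z\Big|,\qquad\mathcal P^*u=\sup_{i\in\Z}\mathcal P_{2^i}u,
\]
where $\psi$ runs over the continuous functions on $\R^R$ with $\|\psi\|_1\le1$. Since $|\psi|$ is admissible together with $\psi$, the inequality $|u|\le u'$ implies $\mathcal P_tu\le\mathcal P_tu'$.

\begin{lemma}\label{real}
The operator $\mathcal P^*$ is bounded on $L^p(\R^n)$.
\end{lemma}

\begin{proof}
Put $k_\beta=w\,e(\beta\cdot\F)$. Fourier inversion, for smooth $\psi$ and then by approximation, gives $\mathcal P_1u\le\int_{\R^R}|k_\beta*u|\dd\beta$. Let $B\ge1$, and let $u$ be continuous and supported in $[-2,2]^n$. Apply Proposition \ref{p2} to $f=u(\cdot/N)$ and to the points $\alpha_j=N^{-k_j}\beta_j$ with $B\le|\beta|\le2B$, and let $N\to\infty$. This gives
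\[
\int_{B\le|\beta|\le2B}\|k_\beta*u\|_2\dd\beta\lesssim B^{-c}\|u\|_p.
\]
The kernels $k_\beta$ have a common compact support. By density and localization to unit cubes, it follows that $\big\|\int_{|\beta|\ge B}|k_\beta*u|\dd\beta\big\|_p\lesssim B^{-c}\|u\|_p$ for all $u\in L^p$. In particular, $\mathcal P_1$ is bounded on $L^p$, and hence $\mathcal P_11\lesssim1$.

Let $\mathcal D_l$ be Littlewood--Paley projections to frequencies of size $2^l$, and let $\widetilde{\mathcal D}_l$ be slightly wider ones with $\widetilde{\mathcal D}_l\mathcal D_l=\mathcal D_l$. We have $\|\widetilde{\mathcal D}_lk_\beta\|_1\lesssim(1+|\beta|)2^{-l}$. Taking $B=2^{l/(R+2)}$ shows that $\mathcal P_1\widetilde{\mathcal D}_l$ has norm $O(2^{-cl})$ on $L^p$ for $l\ge1$.

Let $A<\infty$ be the norm of the maximum of finitely many $\mathcal P_{2^i}$. The map
\[
(u_i)_i\longmapsto(\mathcal P_{2^i}\widetilde{\mathcal D}_{l-i}u_i)_i
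\]
has norm $O(2^{-cl})$ on $L^p(\ell^p)$. By positivity it has norm $O(A)$ on $L^p(\ell^\infty)$. After linearization and interpolation, its norm on $L^p(\ell^2)$ is $O(2^{-clp/2}A^{1-p/2})$. Also $\mathcal P_{2^i}u\lesssim M_{HL}u+\sum_{l\ge1}\mathcal P_{2^i}\mathcal D_{l-i}u$. The Littlewood--Paley inequality now gives $A\lesssim1+A^{1-p/2}$, so $A\lesssim1$.
\end{proof}

\subsection*{Proof of Proposition \ref{p3}}
The term of $A^Q_{N,\lambda}f(x)$ belonging to $a/q$ equals
\begin{equation}\label{kernel}
e\Big(-\frac{a\cdot\lambda}q\Big)N^{-n}\sum_yf(y)\,e\Big(\frac{a\cdot\F(x-y)}q\Big)\,\omega\Big(\frac{x-y}N\Big),\qquad\omega=w\cdot(\psi\circ\F).
\end{equation}
Here $\psi$ is a translate of the inverse Fourier transform of $\chi(N^{-\eta}\,\cdot)$. Thus $\|\psi\|_1\lesssim1$, and $\omega$ has Lipschitz constant $O(N^{\eta(R+1)})$.

Choose an admissible scale $N_Q\asymp Q^{1/\gamma}$ with $N_Q^\gamma\ge Q$, and tile $\R^n$ by half-open lattice cubes $B$ of side $N_Q$. For $v\in(\Z/q\Z)^n$, define
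\[
u_{a/q,v}(z)=N_Q^{-n}\sum_{y\in B\cap\Z^n}f(y)\,e\big(a\cdot\F(v-y)/q\big)\qquad(z\in B).
\]
For lattice points $x\in B$, the value $u_{a/q,x}(x)$ equals $K_{a/q}(f\mathbf 1_B)(x)$ at scale $N_Q$. Apply Proposition \ref{p2} at that scale. For $\Omega$ take the union of the boxes $\|\alpha_j-a_j/q\|\le N_Q^{-k_j}$ with $Q\le q<2Q$, and let $\alpha^*$ be the center of the box containing $\alpha$. For $z\in B$ this gives
\[
\sum_{a/q}\Big(q^{-n}\sum_v|u_{a/q,v}(z)|^2\Big)^{1/2}\lesssim Q^{-c}\|f\mathbf 1_B\|_{p,N_Q}.
\]
Since $1<p<2$, raising this to the power $p$ and integrating yields
\begin{equation}\label{arith}
\sum_{a/q}q^{-n}\sum_v\|u_{a/q,v}\|_{L^p(\R^n)}^p\lesssim Q^{-cp}\|f\|_p^p.
\end{equation}

Let $x'\in x+[0,q)^n$. In \eqref{kernel}, replace $\omega((x-y)/N)$ by the mean of $\omega((x'-z)/N)$ over the cube $B$ containing $y$. The result is $O(\mathcal P^*u_{a/q,x}(x'))$. Recall that $Q\le N^\eta$ and $\eta=\gamma/4$. The error, summed over all $a/q$, is therefore
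\[
\lesssim N^{2\eta(R+1)}N_QN^{-1}M_{HL}f(x)\lesssim N^{-1/2}M_{HL}f(x)\le Q^{-1}M_{HL}f(x).
\]
Hence
\[
\sup_{N,\lambda}|A^Q_{N,\lambda}f|\lesssim\sum_{a/q}G_{a/q}+Q^{-1}M_{HL}f,\qquad G_{a/q}(x)=\inf_{x'\in x+[0,q)^n}\mathcal P^*u_{a/q,x}(x').
\]
Summing over each residue class modulo $q$ gives $\|G_{a/q}\|_p^p\le q^{-n}\sum_v\|\mathcal P^*u_{a/q,v}\|_p^p$. There are $O(Q^{R+1})$ fractions. By H\"older's inequality, Lemma \ref{real} and \eqref{arith},
\[
\Big\|\sum_{a/q}G_{a/q}\Big\|_p\lesssim Q^{(R+1)/\mu-c}\|f\|_p.
\]
Since $\mu$ is large in terms of $D$, the proposition follows. \qed

\section{Quadrics, additive systems and simplices}\label{s7}

We now prove the corollary. In case (i) we have $\Delta=1$. The minimum in \eqref{mu} is attained at a rational subsystem, so $\mu\ge r(R)/D$. Theorem \ref{thm2} applies when $r(R)$ is large.

In case (ii), the subsystems of $\F$ correspond to those of $\phi$, and $n(X)$ is multiplied by $d$. Hence $\mu(\F)=d\mu(\phi)$. The space $J_k$ is a direct sum of $d$ spaces of bounded dimension, in disjoint sets of variables. An element with $m$ nonzero components has rank at least $m$. So the elements of rank at most $r$ form a set of dimension $O_\phi(r)$. Taking $r\asymp\sqrt d$ gives $\Delta=O_\phi(\sqrt d)$, and Theorem \ref{thm2} applies for large $d$.

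Case (iii) is case (ii) with $\phi=(t_it_j)_{1\le i\le j\le s}$. A subsystem of $\phi$ with $n(X)=m$ has $D(X)\le m(m+1)$, with equality for the whole system. Thus $\mu(\phi)=1/(s+1)$ and $p_0=d/(d-s-1)$. \qed

\medskip
A simple configuration shows the role of subsystems. Take a triangle with one pendant edge, described by the forms $u_1\cdot u_1$, $u_1\cdot u_2$, $u_2\cdot u_2$ and $u_3\cdot u_3$. Here $n/D=3d/8$. The triangle alone gives $\mu\le d/3$, so the critical exponent is strictly larger than $n/(n-D)$.

\section{Final remarks}\label{s8}

In degree three or more, large rank does not by itself imply the formula of Theorem \ref{thm2}. Let $x,y\in\Z^m$ with $m\ge4$, and consider
\[
F(x,y)=x_1^3+\dots+x_m^3+x_1(y\cdot y).
\]
This form has rank $m+1$, and $\mu=2m/3$. Let $f$ be the indicator of $\{x=0,\ |y|\le2N\}$. At each of the $\asymp N^{2m-1}$ points with $x_1=0$ and $|x|,|y|\le N$, we have $\M f\gtrsim N^{3-m}$. Boundedness on $\ell^p$ thus requires $p\ge(m-1)/(m-3)$, which exceeds $\mu/(\mu-1)$. The derivatives $x_1(h\cdot y)$ form an $m$-dimensional space of forms of rank at most $2$, and this is the degeneracy that $\Delta$ measures.

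The main question left open is the number of variables. Kim and Yeon \cite{KY} recently proved the asymptotic formula for nonsingular quadratic systems when $n\ge4R+1=2D+1$. It is natural to ask whether Theorem \ref{thm1} holds whenever $n>2D$. For a diagonal form of degree $k$, even the case $p=\infty$ would give the expected upper bound in Waring's problem with $2k+1$ summands. Our method does not approach this range.

\end{document}
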